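# The Rigidity of Complex Hyperbolic Lattices in Large Codimension

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Statement of the results
3. Taylor coefficients
4. Proofs of lemmas
5. Integration by parts
6. Proof of the gap theorem
7. Proof of the rigidity theorem
8. Notation

## 1. Introduction

By Mostow's rigidity theorem, a lattice in $PU(n,1)$, $n\ge2$, determines its action on complex hyperbolic $n$-space. We show that when $n$ is large, the lattice recovers this action inside complex hyperbolic spaces of much larger dimension. Every discrete and faithful action of the lattice on $\mathbb CH^m$, with $m\le n^2/(50\log n)$, preserves a totally geodesic copy of $\mathbb CH^n$. The lattice may be uniform or not, and arithmetic or not. Precise statements are in §2.

Moduli theory supplies many examples of one ball quotient mapping to another. Allcock, Carlson and Toledo [1] identified the moduli space of stable cubic surfaces with a quotient of $\mathbb CH^4$. They found lattices of Deligne and Mostow [7] inside the monodromy group, acting on the totally geodesic loci of nodal surfaces. One would like to know whether total geodesy is forced by the inclusion of groups. Superrigidity cannot be invoked, since it fails for $PU(n,1)$. In low dimensions there are non-arithmetic lattices [7], and there are surjective holomorphic maps between ball quotients that are not coverings [8], [21]. In real hyperbolic geometry the answer is negative, because of bending. In the complex case it is an old conjecture that every convex cocompact representation of a uniform lattice of $PU(n,1)$, $n\ge2$, in $PU(m,1)$ preserves a copy of $\mathbb CH^n$; see [9] and Conjecture 1.4 of [12].

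Earlier results each need a further hypothesis. Goldman and Millson [10] treated representations near the standard one. Corlette [6] treated representations of maximal volume, and his theorem was extended to non-uniform lattices in [3] and [14]. Cao and Mok [4] proved that holomorphic immersions of compact ball quotients are totally geodesic when $m\le2n-1$, and To [20] extended this to proper immersions in finite volume. The results of [9] and [12] require a boundary map that is $C^2$, or Hölder of exponent greater than $1/2$. We assume only that the representation is discrete and faithful.

We deduce rigidity from a gap theorem that applies to all equivariant holomorphic maps $\mathbb CH^n\to\mathbb CH^m$, discrete or not. The normalized Toledo invariant $\tau$ of such a map lies in $[0,1]$, and $\tau=1$ characterizes the totally geodesic embeddings. We prove that if $n$ is large and $m$ is at most a small multiple of $n^2$, then $\tau$ takes no value in $[50\,n^{-1}\log n,\,1)$. An orbit count shows that $\tau\ge n/m$ for a discrete and faithful representation, and rigidity follows.

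The proof of the gap theorem computes one average of Taylor coefficients in two ways. Invariance of Haar measure bounds it from above. The negative curvature of the target bounds it from below. The dimension of the target enters only through the rank of the Hessian of the map. Combining positivity with identities on $\Gamma\backslash G$ is in the spirit of the bootstrap method of [15]. We also use the harmonic map theorems of [18], [5], [6] and [14], and the Khovanskii–Teissier inequalities [11].

We do not settle the whole conjecture. The threshold for $n$ is effective, but we have not computed it, and our theorems say nothing in small dimensions such as the dimension four of [1]. They also say nothing when $m$ exceeds $n^2$.

## 2. Statement of the results

In this section we state the two main theorems and their corollaries, and we outline the proofs.

(2.1) We take $\mathbb CH^n$ to be the unit ball of $\mathbb C^n$, with Kähler form
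$$\omega=-i\partial\bar\partial\log(1-|z|^2)$$
and distance given by $\cosh^2d(0,z)=(1-|z|^2)^{-1}$. A ball of radius $R$ has volume proportional to $\sinh^{2n}R$. We use the same conventions on $\mathbb CH^m$. Throughout, $\Gamma$ is a lattice in $G=PU(n,1)$ and $X=\Gamma\backslash\mathbb CH^n$.

A representation $\rho:\Gamma\to PU(m,1)$ is *standard* if there is a $\rho$-equivariant, totally geodesic, isometric embedding $\mathbb CH^n\to\mathbb CH^m$ that is holomorphic or antiholomorphic.

**(2.2) Theorem.** *There is an absolute constant $n_0$ with the following property. If $n\ge n_0$ and $m\le n^2/(50\log n)$, then every discrete and faithful representation of a lattice of $PU(n,1)$ in $PU(m,1)$ is standard.*

Since complete complex hyperbolic manifolds are aspherical, the theorem has the following geometric form.

**(2.3) Corollary.** *Let $n$ and $m$ be as in Theorem 2.2. Let $X$ and $Y$ be complete complex hyperbolic manifolds of dimensions $n$ and $m$, with $X$ of finite volume. Then every $\pi_1$-injective map $X\to Y$ is homotopic to a totally geodesic isometric immersion.*

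(2.4) Let $f:\mathbb CH^n\to\mathbb CH^m$ be holomorphic, and equivariant for an arbitrary representation of $\Gamma$. By the Schwarz lemma the eigenvalues of $f^*\omega$ with respect to $\omega$ lie in $[0,1]$. We write $u$ for their sum and $\bar u$ for the mean of $u$ over $X$. The normalized Toledo invariant is
$$\tau(f)=\frac{\bar u}{n}=\frac{\int_Xf^*\omega\wedge\omega^{n-1}}{\int_X\omega^n}.$$

**(2.5) Theorem.** *There are absolute constants $c>0$ and $n_0$ with the following property. Let $n\ge n_0$ and $m\le cn^2$, and let $f$ be as in (2.4). Then either $f$ is a totally geodesic isometric embedding, or*
$$\tau(f)<\frac{50\log n}{n}.$$

(2.6) Suppose that $\Gamma$ is uniform and torsion-free. The normalized volume of $\rho:\Gamma\to PU(m,1)$ is
$$\operatorname{vol}(\rho)=\int_X(f^*\omega)^n\Big/\int_X\omega^n,$$
where $f$ is any smooth equivariant map. Corlette's theorem says that $|\operatorname{vol}(\rho)|=1$ only for standard $\rho$. We obtain the same conclusion from a much weaker hypothesis.

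**(2.7) Corollary.** *If $n\ge n_0$, $m\le cn^2$ and $|\operatorname{vol}(\rho)|\ge(50\,n^{-1}\log n)^n$, then $\rho$ is standard.*

(2.8) **Remark.** Theorem 2.5 fails for $m=\infty$. For $0<t<1$ the series $1-(1-|z|^2)^t$ has positive coefficients, so it is the squared norm of a holomorphic map $f$ into the ball of a Hilbert space. This map is equivariant for all of $G$, and $\tau(f)=t$. See [16] for these representations.

(2.9) **Remark.** Suppose that a non-trivial Galois conjugate of a non-arithmetic lattice has signature $(n,1)$ and a holomorphic period map $f$ to the ball, as happens in examples of [7]. Then $\tau(f)$ is the Lyapunov exponent of that conjugate; compare [13] and Lemma 7.1. By Theorem 2.5 such exponents tend to zero with $1/n$, uniformly over all lattices. Arithmeticity would require them to vanish, and we do not prove this.

(2.10) The proofs are organized as follows. In §3 we expand the Kähler potential of $f^*\omega$ at every point of $X$ and state the estimates that we need for its terms. They are proved in §4. In §5 we bound from above the mean inner product of two consecutive terms. In §6 we compare this with a pointwise lower bound that carries the factor $u$. Terms of degrees two and three exclude $1/2\le\tau<1$, and terms of degrees three and four exclude the rest of the interval. Theorem 2.2 and Corollary 2.7 are deduced in §7.

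## 3. Taylor coefficients

This section sets up the calculus of Taylor coefficients. Its lemmas are proved in §4. After passing to a subgroup of finite index we may assume that $\Gamma$ is torsion-free. In §§3–6 the letter $C$ denotes positive absolute constants, which may change from line to line. They do not depend on $n$, $m$, $\Gamma$, $f$, or the constant $c$ of Theorem 2.5.

(3.1) Let $\mathcal P_{k,l}$ be the space of polynomials on $\mathbb C^n$ that are homogeneous of degree $k$ in $z$ and of degree $l$ in $\bar z$. We use the $U(n)$-invariant hermitian product for which the monomials are orthogonal and $\|z^I\bar z^J\|^2=I!\,J!$. Multiplication by $z_i$ is adjoint to $\partial_i$, and multiplication by $\bar z_i$ is adjoint to $\bar\partial_i$. Hence multiplication by $r=|z|^2$ is adjoint to $D=\sum\partial_i\bar\partial_i$.

A polynomial $h$ is *harmonic* if $Dh=0$. Every $P\in\mathcal P_{k,l}$ is an orthogonal sum of terms $r^jh$ with $h$ harmonic, and we write $P^\circ$ for the term with $j=0$. For harmonic $h\in\mathcal P_{k,l}$,
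$$D(r^jh)=j(n+k+l+j-1)\,r^{j-1}h.\tag{3.1.1}$$
In bidegrees at most $(4,4)$ we have
$$\|rP\|^2\le Cn\|P\|^2,\qquad\|DP\|^2\le Cn\|P-P^\circ\|^2,\qquad\|PQ\|\le C\|P\|\,\|Q\|.\tag{3.1.2}$$
The first inequality follows from (3.1.1), and the second is its adjoint. The third holds because symmetrization of tensors is an orthogonal projection.

(3.2) We call $P\in\mathcal P_{k,k}$ *positive*, and write $P\succeq0$, if $P=|q|^2$ for some vector-valued holomorphic polynomial $q$. Identify $\mathcal P_{k,k}$ with the endomorphisms of $\mathcal P_{k,0}$. Then positive polynomials are the positive semidefinite endomorphisms, $\|P\|$ is the Hilbert–Schmidt norm, and $\operatorname{tr}P=D^kP/k!$. The mean of $P$ over the unit sphere is $\operatorname{tr}P/\big(n(n+1)\cdots(n+k-1)\big)$.

Sums, products and $D$ preserve positivity. Two positive polynomials have non-negative inner product, so $0\preceq P\preceq Q$ implies $\|P\|\le\|Q\|$. We also have $|q\otimes q'|^2=|q|^2|q'|^2$ and
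$$\tfrac12|q|^2-|q'|^2\preceq|q+q'|^2\preceq2|q|^2+2|q'|^2.\tag{3.2.1}$$
Finally, if $P=|q|^2$ and $q$ takes values in $\mathbb C^m$, then $P$ has rank at most $m$. Therefore
$$\|P\|\le\operatorname{tr}P\le\sqrt m\,\|P\|.\tag{3.2.2}$$

(3.3) Let $\mu$ be the invariant probability measure on $\Gamma\backslash G$, and let $\mathbb E$ denote the mean with respect to $\mu$. For a smooth real function $\phi$ on the ball and $g\in G$, let $\phi_{k,l}(g)\in\mathcal P_{k,l}$ be the Taylor term at $0$ of $z\mapsto\phi(gz)$. We abbreviate $\phi_{k,k}$ to $\phi_k$.

We call $\phi$ a *potential* if $i\partial\bar\partial\phi$ is $\Gamma$-invariant and each $\phi_{k,l}$ with $k,l\ge1$ is bounded on $G$. These terms are then functions on $\Gamma\backslash G$. The invariant Laplacian is
$$\Delta=(1-r)\Big(D-\sum z_i\bar z_j\partial_i\bar\partial_j\Big),$$
and $\Delta\phi$ is the trace of $i\partial\bar\partial\phi$. Comparing Taylor terms gives
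$$(\Delta\phi)_{k,l}=D\phi_{k+1,l+1}-kl\,\phi_{k,l}-r\big(D\phi_{k,l}-(k-1)(l-1)\phi_{k-1,l-1}\big),\tag{3.3.1}$$
where terms with a negative index are zero. Thus if $\phi$ is a potential, then $\Delta\phi$ is a $\Gamma$-invariant function whose Taylor terms of every bidegree are bounded. In particular it is again a potential.

(3.4) Now fix $f$ as in (2.4) and put $\psi=-\log(1-|f|^2)$, so that $\Delta\psi=u$. Given $g\in G$, compose $f\circ g$ with an automorphism of the target to obtain a map $F$ with $F(0)=0$. Write $F=F_1+F_2+\cdots$ as a sum of homogeneous parts. Up to a pluriharmonic function, $\psi\circ g$ equals
$$-\log(1-|F|^2)=\sum_{j\ge1}|F^{\otimes j}|^2/j.$$
Since $|F(z)|\le|z|$, the Cauchy estimates show that $\psi$ is a potential. Set
$$a=|F_1|^2,\qquad x=|F_2|^2,\qquad y=|F_3|^2.$$
Then $0\preceq a\preceq r$ and $\operatorname{tr}a=u$, so $\|a\|^2\le u\le n$. Expanding the series, we find
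$$\begin{aligned}
\psi_1&=a,\qquad\psi_2=x+\tfrac12a^2,\\
\psi_3&=y+\tfrac12|F_1\otimes F_2+F_2\otimes F_1|^2+\tfrac13a^3,\\
\psi_4&\succeq\tfrac12|F_1\otimes F_3+F_3\otimes F_1+F_2\otimes F_2|^2.
\end{aligned}\tag{3.4.1}$$
Let $u^*(g)$ denote the mean of $u(gz)$ over the sphere $|z|=1/2$.

**(3.5) Lemma.** *At every point of $\Gamma\backslash G$ we have $\|\psi_k\|\le Cn^k$ for $1\le k\le3$, and*
$$\|Dx\|^2\le Cn\operatorname{tr}x,\qquad\operatorname{tr}x\le Cn\,u^*\le Cn^2.$$

The next lemma is the source of the factor $u$. It is a relative of Bombieri's inequality for products of polynomials [2].

**(3.6) Lemma.** *Let $P\in\mathcal P_{k,k}$ be positive, and let $q:\mathbb C^n\to\mathbb C^m$ be holomorphic and homogeneous of degree $k$. Then*
$$\big\langle rP,\ |F_1\otimes q+q\otimes F_1|^2\big\rangle\ \ge\ u\,\langle P,|q|^2\rangle-4\,\langle DP,D|q|^2\rangle.$$

We will need to replace $u$ by its mean. There is no uniform spectral gap for the manifolds $X$, so we use the Hodge index theorem instead. The following lemma is well known when $X$ is compact [11].

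**(3.7) Lemma.** *Let $\beta$ be a smooth, bounded, closed real $(1,1)$-form on $X$. Let $v$ be its trace and $\beta^\circ$ its trace-free part, regarded as a hermitian matrix. Then*
$$\mathbb E\,v^2-(\mathbb E\,v)^2\le\frac n{n-1}\,\mathbb E\|\beta^\circ\|^2.$$
*If moreover $\beta\ge0$, then $\mathbb E\det\beta\le(\mathbb E\,v/n)^n$.*

Put $s=\min(\bar u,\,n-\bar u)$.

**(3.8) Lemma.** *We have*
$$\mu\{u\le\bar u/2\}\le e^{-\bar u/7}\qquad\text{and}\qquad\mu\{u^*\ge3\bar u\}\le e^{-\bar u}.$$
*If $\bar u\ge n/2$ and $n$ is large, then $\mu\{u\le n/4\}\le(0.9)^ns^2$.*

**(3.9) Lemma.** $\ \mathbb E\|x\|^2\ge n^2s^2/(64m)$.

## 4. Proofs of lemmas

**Proof of Lemma 3.5**

(4.1) Applying the Cauchy estimates on complex lines gives $|F_k(z)|\le|z|^k$. Hence $\psi_k\le C$ on the unit sphere for $k\le3$. Since $\psi_k$ is positive, $\|\psi_k\|\le\operatorname{tr}\psi_k\le Cn^k$.

Polarization gives $|\partial_iF_2(z)|\le C|z|$. So the hermitian form $Dx=\sum|\partial_iF_2|^2$ has eigenvalues at most $Cn$. Its trace is $2\operatorname{tr}x$, and the bound on $\|Dx\|^2$ follows.

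The metric of the target is at least the Euclidean metric, and that of the source is at most $(1-r)^{-2}$ times the Euclidean metric. Therefore
$$u(gz)\ge(1-r)^2\sum|\partial_iF(z)|^2.$$
Homogeneous holomorphic polynomials of different degrees are orthogonal on the sphere $|z|=1/2$. Averaging over it and keeping only $F_2$, we get $u^*\ge(3/4)^2\operatorname{tr}x/(2n)$. Finally $u^*\le n$.

**Proof of Lemma 3.6**

(4.2) By linearity we may take $P=|p|^2$ with $p$ scalar. Then $rP=\sum|z_ip|^2$, and the left side of the inequality is
$$\sum_i\big|\langle F_1\otimes q+q\otimes F_1,\ z_ip\rangle\big|^2,$$
where the inner products are taken componentwise and lie in $\mathbb C^m\otimes\mathbb C^m$. Put $e_i=\partial_iF_1$ and $w=\langle q,p\rangle$, both in $\mathbb C^m$. By adjunction,
$$\langle F_1\otimes q,z_ip\rangle=e_i\otimes w+t_i,\qquad t_i=\sum_je_j\otimes\langle\partial_iq,\partial_jp\rangle.$$
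Since $F_1$ is a contraction,
$$\sum_i|t_i|^2\le\sum_{i,j}|\langle\partial_iq,\partial_jp\rangle|^2=\langle DP,D|q|^2\rangle.$$
Now $|e_i\otimes w+w\otimes e_i|^2\ge2|e_i|^2|w|^2$, and the sum of $t_i$ and its transpose has norm at most $2|t_i|$. So the $i$-th summand is at least $|e_i|^2|w|^2-4|t_i|^2$. The lemma follows because $\sum|e_i|^2=u$ and $|w|^2=\langle P,|q|^2\rangle$.

**Proof of Lemma 3.7**

(4.3) Let $\Omega$ be a product of $n-2$ closed $(1,1)$-forms, each lying between two positive multiples of $\omega$. We claim that every bounded closed real $(1,1)$-form $\beta$ satisfies
$$\int_X\beta\wedge\omega\wedge\Omega=0\quad\Longrightarrow\quad\int_X\beta^2\wedge\Omega\le0.\tag{4.3.1}$$
Put $\nu=\omega^2\wedge\Omega$ and $Lw=(i\partial\bar\partial w\wedge\omega\wedge\Omega)/\nu$. The operator $L$ is uniformly elliptic and symmetric with respect to $\nu$.

An $L^2$ function $w$ orthogonal to $L(C_c^\infty)$ is a smooth solution of $Lw=0$. For a cutoff function $\chi$, integration by parts bounds $\int\chi^2|dw|^2$ by a fixed multiple of $\int w^2|d\chi|^2$. Since $X$ is complete, $w$ is constant. Thus $L(C_c^\infty)$ is dense among the $L^2$ functions of mean zero.

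We may therefore choose $w_j\in C_c^\infty$ so that the forms $\beta_j=\beta+i\partial\bar\partial w_j$ satisfy $(\beta_j\wedge\omega\wedge\Omega)/\nu\to0$ in $L^2$. Alexandrov's inequality for mixed discriminants (see [11], [19]) says that, pointwise,
$$(\beta_j^2\wedge\Omega)/\nu\le\big((\beta_j\wedge\omega\wedge\Omega)/\nu\big)^2.$$
By Stokes' theorem $\int\beta_j^2\wedge\Omega=\int\beta^2\wedge\Omega$. Letting $j\to\infty$ proves (4.3.1).

(4.4) For the first assertion of the lemma, subtract a multiple of $\omega$ from $\beta$ so that $\mathbb E\,v=0$, and take $\Omega=\omega^{n-2}$. The density of $\beta^2\wedge\Omega$ is a positive constant times
$$v^2-\|\beta\|^2=\tfrac{n-1}n\,v^2-\|\beta^\circ\|^2,$$
so (4.3.1) gives the result.

For the second assertion we may replace $\beta$ by $\beta+\varepsilon\omega$ and let $\varepsilon\to0$. Put $d_j=\int\beta^j\wedge\omega^{n-j}/\int\omega^n$. Apply (4.3.1) to $\beta-(d_j/d_{j-1})\omega$ with $\Omega=\beta^{j-1}\wedge\omega^{n-j-1}$. This gives $d_{j-1}d_{j+1}\le d_j^2$. Since $d_0=1$, we conclude that $d_n\le d_1^n$.

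**Proof of Lemma 3.8**

(4.5) For $0\le t\le1$ we have $1-t/2\ge2^{-t}$ and $1+t\ge2^t$. Applying Lemma 3.7 to $\omega-\frac12f^*\omega$ and to $\omega+f^*\omega$, we obtain
$$\mathbb E\,2^{-u}\le e^{-\bar u/2},\qquad\mathbb E\,2^u\le e^{\bar u}.$$
By Jensen's inequality and the invariance of $\mu$, also $\mathbb E\,2^{u^*}\le e^{\bar u}$. The first two bounds now follow from Markov's inequality, since $(1-\log2)/2>1/7$ and $e^2<8$.

Suppose next that $\bar u\ge n/2$, and let $\beta=2\omega-f^*\omega$. Then $\det\beta\ge1+(n-u)$ and $\det\beta\ge2^{n-u}$. Since $s/n\le1/2$, Lemma 3.7 and the binomial theorem give
$$\mathbb E\big[\det\beta-1-(n-u)\big]\le(1+s/n)^n-1-s\le(2s/n)^2(3/2)^n.$$
The integrand is non-negative, and it is at least $2^{3n/4}-1-n$ where $u\le n/4$. The last bound follows because $(3/2)\,2^{-3/4}<0.9$.

**Proof of Lemma 3.9**

(4.6) By (3.3.1) we have $D\psi_2=(\Delta\psi)_1+a+ur$. Applying $D$ gives $D^2\psi_2=\Delta u+(n+1)u$. Since $D^2(a^2/2)=u^2+\|a\|^2$, we obtain the Bochner formula
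$$2\operatorname{tr}x=\Delta u+(n+1)u-u^2-\|a\|^2\ \ge\ \Delta u+u(n-u).$$
The function $u$ has bounded derivatives, so $\mathbb E\,\Delta u=0$.

Next, $\|a^\circ\|^2=\|a\|^2-u^2/n\le u(n-u)/n$. By Lemma 3.7 the variance of $u$ is at most $\mathbb E[u(n-u)]$. This variance equals $\bar u(n-\bar u)-\mathbb E[u(n-u)]$. Therefore
$$\mathbb E\operatorname{tr}x\ge\tfrac12\mathbb E[u(n-u)]\ge\tfrac14\bar u(n-\bar u)\ge ns/8.$$
Now apply (3.2.2) to $x=|F_2|^2$.

## 5. Integration by parts

Our aim here is Proposition 5.6, an upper bound for the mean of $\langle r\phi_k,\phi_{k+1}\rangle$. It holds for every potential $\phi$ and does not involve the map $f$. We write $\Lambda=-\Delta$.

(5.1) The complexified Lie algebra of $G$ contains the vector fields
$$\xi_i=\partial_i-\bar z_i\sum_j\bar z_j\bar\partial_j,\qquad\bar\xi_i=\bar\partial_i-z_i\sum_jz_j\partial_j.$$
They act on functions on $\Gamma\backslash G$ by differentiating right translation. On Taylor terms the action is
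$$\begin{aligned}
\xi_i\phi_{k,l}&=\partial_i\phi_{k+1,l}-(l-1)\bar z_i\phi_{k,l-1},\\
\bar\xi_i\phi_{k,l}&=\bar\partial_i\phi_{k,l+1}-(k-1)z_i\phi_{k-1,l}.
\end{aligned}\tag{5.1.1}$$
If $P$ and $Q$ are bounded polynomial-valued functions with bounded derivatives, the invariance of $\mu$ gives
$$\mathbb E\langle\xi_iP,Q\rangle=-\mathbb E\langle P,\bar\xi_iQ\rangle.\tag{5.1.2}$$
In particular $\Lambda$ is symmetric and non-negative for the form $\mathbb E[ww']$, on invariant functions with bounded Taylor terms.

For potentials $\phi,\chi$ and $k,l\ge1$, define
$$B_{k,l}(\phi,\chi)=\mathbb E\langle\phi_{k,l}^\circ,\chi_{k,l}^\circ\rangle.$$
We use the same notation for $k=0$ when both arguments are invariant functions with bounded Taylor terms. Since potentials are real, $B_{l,k}$ is the complex conjugate of $B_{k,l}$. So $B_{k,k}$ is real and symmetric.

**(5.2) Lemma.** *For $k,l\ge1$,*
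$$(k+1)\,B_{k+1,l}(\phi,\chi)=\frac{n+k-1}{n+k+l-1}\,B_{k,l}\big(\phi,\,(k(n+k)+\Lambda)\chi\big).$$
*The formula also holds for $k=0$ if $\phi$ is an invariant function with bounded Taylor terms.*

(5.3) **Proof:** Apply (5.1.2) to $P=\phi_{k,l}^\circ$ and $Q_i=\partial_i\chi_{k+1,l}^\circ$, and sum over $i$. Each $Q_i$ is harmonic, and
$$\sum z_iQ_i=(k+1)\chi_{k+1,l}^\circ,\qquad\sum\bar\partial_iQ_i=0.$$
By (5.1.1) the left side is therefore $(k+1)B_{k+1,l}(\phi,\chi)$. The right side is
$$-\mathbb E\sum_i\big\langle(z_iP)^\circ,\ \bar\partial_i\chi_{k+1,l+1}-kz_i\chi_{k,l}\big\rangle.$$
Put $d=n+k+l$ and $\theta=(n+k-1)/(d-1)$. By (3.1.1) we have $(z_iP)^\circ=z_iP-r\,\bar\partial_iP/(d-1)$. Hence
$$\sum\bar z_i(z_iP)^\circ=\theta rP,\qquad\sum\partial_i(z_iP)^\circ=\theta d\,P.$$
So the right side equals $\theta\,\mathbb E\langle P,\ kd\,\chi_{k,l}-D\chi_{k+1,l+1}\rangle$. By (3.3.1), $D\chi_{k+1,l+1}$ is congruent to $kl\,\chi_{k,l}-(\Lambda\chi)_{k,l}$ modulo multiples of $r$. These multiples are orthogonal to $P$, and the lemma follows.

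(5.4) The case $k=0$, $l=1$ gives
$$B_{1,1}(\Lambda\phi,\chi)=\tfrac{n-1}n\,B_{0,1}(\Lambda\phi,\Lambda\chi).$$
Thus $\Lambda$ is symmetric and non-negative for $B_{1,1}$. Fix a potential $\phi$, and for a real polynomial $p(\lambda)$ put
$$[p]=B_{1,1}(\phi,p(\Lambda)\phi).$$
A polynomial that is non-negative on $[0,\infty)$ is a sum of terms $q^2$ and $\lambda q^2$. Hence $[p]\le[p']$ whenever $p\le p'$ on $[0,\infty)$. The same monotonicity holds for $\mathbb E[v\,p(\Lambda)v]$, where $v=\Delta\phi$.

Using Lemma 5.2 to raise the two indices in turn, we obtain for $k=1,2,3$
$$B_{k,k}(\phi,\chi)=\gamma_k\,B_{1,1}(\phi,\pi_k(\Lambda)\chi),\qquad\pi_k(\lambda)=\prod_{j=1}^{k-1}\big(j(n+j)+\lambda\big)^2.\tag{5.4.1}$$
Here the numbers $\gamma_k$ satisfy $C^{-1}\le\gamma_k\le1$.

(5.5) The other components of $\phi_k$ are controlled by the same polynomials. Write $\phi_k=\sum_{j=0}^kr^{k-j}h_{k,j}$, with $h_{k,j}\in\mathcal P_{j,j}$ harmonic. By (3.3.1), (3.1.1) and induction on $k$,
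$$h_{k,j}=\big(p_{k,j}(\Lambda)\phi\big)_j^\circ\quad(j\ge1),\qquad h_{k,0}=\tfrac1n\,p_{k,0}(\Lambda)v.$$
The polynomials start from $p_{j,j}=1$ and $p_{j-1,j}=0$ for $j\ge1$, and from $p_{1,0}=1$. They satisfy
$$(k+1-j)(n+k+j)\,p_{k+1,j}=\big(k^2+(k-j)(n+k+j-1)-\lambda\big)p_{k,j}-(k-1)^2p_{k-1,j}.$$
Consequently, for $\lambda\ge0$ and $1\le j\le k\le3$,
$$|p_{k,j}(\lambda)|\le C(1+\lambda/n)^{k-j},\qquad|p_{k,0}(\lambda)|\le C(1+\lambda/n)^{k-1}.\tag{5.5.1}$$
We set
$$\bar v=\mathbb E\,v,\qquad T_k=\mathbb E\|\phi_k^\circ\|^2=\gamma_k[\pi_k],\qquad S_k=T_k+n^{k-1}\bar v^2.$$

**(5.6) Proposition.** *Every potential $\phi$ satisfies the following.*

(1) $\mathbb E\|\phi_k-\phi_k^\circ\|^2\le CS_k/n$ *and* $\mathbb E\|D\phi_k\|^2\le CS_k$, *for $k=1,2,3$.*

(2) $n^2T_{k-1}\le CT_k$ *and* $n^2\,\mathbb E\|\phi_{k-1}\|^2\le CS_k$, *for $k=2,3$.*

(3) $\mathbb E\langle r\phi_k,\phi_{k+1}\rangle\le CS_k$, *for $k=2,3$.*

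(4) $|\mathbb E\langle r^2\phi_1,\phi_3\rangle|\le CS_2$.

(5.7) **Proof:** For $1\le j\le k$ we have $\pi_k\ge(n+\lambda)^{2(k-j)}\pi_j$ on $[0,\infty)$. By (5.4.1) and (5.5.1),
$$\mathbb E\|h_{k,j}\|^2=\gamma_j[\pi_jp_{k,j}^2]\le Cn^{-2(k-j)}T_k.$$
For any real polynomial $p$, Lemma 3.7 applied to $i\partial\bar\partial(p(\Lambda)\phi)$ gives
$$\mathbb E\,(p(\Lambda)v)^2\le p(0)^2\bar v^2+2[p^2].\tag{5.7.1}$$
Hence $\mathbb E\,h_{k,0}^2\le C(n^{-2}\bar v^2+n^{-2k}T_k)$. Multiplication by $r^{k-j}$ increases squared norms by a factor of at most $Cn^{k-j}$. Summing over $j<k$ proves the first half of (1). The second half follows from (3.1.2).

The first half of (2) holds because $\pi_k\ge n^2\pi_{k-1}$. The second half follows from it and from (1).

For (3), the main point is a sign. The number $\mathbb E\langle\phi_k,(\Delta\phi)_k\rangle$ is a combination, with positive coefficients, of the numbers $-[\lambda\pi_jp_{k,j}^2]$ and $-\mathbb E[h_{k,0}\Lambda h_{k,0}]$. By (5.4) it is at most zero. Pairing (3.3.1) with $\phi_k$ therefore gives
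$$\mathbb E\langle r\phi_k,\phi_{k+1}\rangle\le k^2\,\mathbb E\|\phi_k\|^2+\mathbb E\|D\phi_k\|^2-(k-1)^2\,\mathbb E\langle D\phi_k,\phi_{k-1}\rangle.$$
By (1) and (2) the right side is at most $CS_k$.

Only the components $j=0,1$ contribute to (4). Since $|p_{3,1}|$ and $|p_{3,0}|$ are at most $C(1+\lambda/n)^2$, monotonicity gives
$$|\mathbb E\langle r^2\phi_1,\phi_3\rangle|\le Cn^2\big[(1+\lambda/n)^2\big]+Cn\,\mathbb E\big((1+\Lambda/n)v\big)^2.$$
By (5.4.1) and (5.7.1) this is at most $C(T_2+n\bar v^2)=CS_2$.

## 6. Proof of the gap theorem

We now prove Theorem 2.5. Assume $m\le cn^2$. We will take the absolute constant $c$ small, and then take $n$ large. Lemma 3.9 gives
$$s^2\le64c\,\mathbb E\|x\|^2.\tag{6.0.1}$$

### Maps with $\tau\ge1/2$

(6.1) Here $s=n-\bar u$, and we will show that $s=0$. Take
$$\phi=\psi+\log(1-r),$$
a potential for $f^*\omega-\omega$. Then $\phi_k=\psi_k-r^k/k$ and $\bar v=-s$. Put $b=r-a$, so that $0\preceq b\preceq r$ and $\phi_1=-b$. By (3.4.1),
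$$\begin{aligned}
P&:=\phi_2-r\phi_1=x+\tfrac12b^2,\\
Q&:=\phi_3-r^2\phi_1=y+\tfrac12|F_1\otimes F_2+F_2\otimes F_1|^2+rb^2-\tfrac13b^3.
\end{aligned}$$
Thus $P$ is positive, and $rb^2-\frac13b^3\succeq\frac23rb^2$. Since $D(rb^2)=(n+4)b^2+rD(b^2)$, we have $\langle rP,rb^2\rangle\ge n\langle P,b^2\rangle$.

Apply Lemma 3.6 with $q=F_2$. Using $x\preceq P$ and $u\le n$, we obtain the pointwise inequality
$$\langle rP,Q\rangle\ \ge\ \tfrac u2\langle P,x\rangle-2\langle DP,Dx\rangle+\tfrac{2n}3\langle P,b^2\rangle\ \ge\ \tfrac u2\|P\|^2-2\|DP\|^2.\tag{6.1.1}$$

(6.2) We next take means. Since $P^\circ=\phi_2^\circ$, parts (1) and (2) of Proposition 5.6 and (3.1.2) show that each of
$$\mathbb E\|DP\|^2,\qquad\mathbb E\|r(P-P^\circ)\|^2,\qquad\mathbb E\|r^2\phi_1\|^2$$
is at most $CS_2$. The polynomial $rP^\circ$ is orthogonal to $r^2\phi_1$, so
$$\langle rP,Q\rangle=\langle r\phi_2,\phi_3\rangle-\langle r^2\phi_1,\phi_3\rangle-\langle r(P-P^\circ),r^2\phi_1\rangle.$$
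By parts (3) and (4), its mean is at most $CS_2$.

Put $N=\mathbb E\|P\|^2$. Then $T_2\le N$, and $s^2\le64cN$ by (6.0.1). Therefore (6.1.1) yields
$$\mathbb E\big[u\|P\|^2\big]\le C(T_2+ns^2)\le C(1+cn)N.\tag{6.2.1}$$

(6.3) On the other hand $\|P\|\le Cn^2$ everywhere. We may assume $64c\le1$, so that $s^2\le N$. For large $n$, Lemma 3.8 then gives
$$\mathbb E\big[u\|P\|^2\big]\ge\frac n4\Big(N-Cn^4(0.9)^ns^2\Big)\ge\frac n8\,N.$$
If $c$ is small and $n$ is large, this is compatible with (6.2.1) only when $N=0$. Thus $s=0$, and $F_1$ is an isometry.

The mean of $\sum_k|F_k|^2$ over the unit sphere is at most $1$, and $F_1$ alone contributes $1$. So $F=F_1$, and $f$ is a totally geodesic isometric embedding.

### Maps with $\tau\le1/2$

(6.4) Here $s=\bar u$. Suppose, for a contradiction, that $\bar u\ge50\log n$. Take $\phi=\psi$, so that $\bar v=\bar u$, and now put
$$P=\psi_3,\qquad N=\mathbb E\|P\|^2\ge T_3.$$
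By (6.0.1), the inequality $x\preceq\psi_2$, and Proposition 5.6(1),
$$\bar u^2\le64c\,\mathbb E\|\psi_2\|^2\le Cc\,(T_2+\bar u^2).$$
For small $c$ this gives $\bar u^2\le T_2$. By Proposition 5.6(2) we then have $n^2\bar u^2\le CT_3$. Hence $S_3\le CN$, and $N\ge1$ for large $n$. The proposition now yields
$$\mathbb E\langle rP,\psi_4\rangle\le CN,\qquad\mathbb E\|DP\|^2\le CN,\qquad n^2\,\mathbb E\|\psi_2\|^2\le CN.\tag{6.4.1}$$

(6.5) We turn to the pointwise lower bound. By (3.4.1) and (3.2.1),
$$\psi_4\succeq\tfrac14|F_1\otimes F_3+F_3\otimes F_1|^2-\tfrac12x^2.$$
Apply Lemma 3.6 with $q=F_3$, and use $y\preceq P$. This gives
$$\langle rP,\psi_4\rangle\ge\tfrac u4\langle P,y\rangle-\|DP\|^2-\tfrac12\langle P,D(x^2)\rangle.$$

For the first term, note that $0\preceq P-y\preceq2ax+\frac13a^3\preceq2a\psi_2$. By (3.1.2), $\|P-y\|^2\le Cn\|\psi_2\|^2$, and so
$$\langle P,y\rangle\ge\tfrac12\|P\|^2-Cn\|\psi_2\|^2.$$

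For the last term, note that
$$D(x^2)=\sum|\partial_iF_2\otimes F_2+F_2\otimes\partial_iF_2|^2\preceq4x\,Dx.$$
Lemma 3.5 gives $\|Dx\|\le Cn\sqrt{u^*}$. Hence $\|D(x^2)\|\le Cn\sqrt{u^*}\,\|\psi_2\|$.

Combining these estimates with $u\le n$, we obtain
$$u\|P\|^2\le8\langle rP,\psi_4\rangle+8\|DP\|^2+Cn^2\|\psi_2\|^2+Cn\sqrt{u^*}\,\|P\|\,\|\psi_2\|.\tag{6.5.1}$$

(6.6) Let $Z$ be the set where $u\le\bar u/2$ or $u^*\ge3\bar u$. By Lemma 3.8 and our assumption on $\bar u$,
$$\mu(Z)\le2e^{-\bar u/7}\le2n^{-7}.$$
By Lemma 3.5, both $\bar u\|P\|^2$ and the last term of (6.5.1) are at most $Cn^7$ everywhere. Their integrals over $Z$ are therefore at most $C$.

It follows that the mean of the left side of (6.5.1) is at least $\bar uN/2-C$. By (6.4.1) and the Cauchy–Schwarz inequality, the mean of the right side is at most $CN+C\sqrt{\bar u}\,N+C$. Since $N\ge1$, we conclude that
$$\bar u\le C\big(1+\sqrt{\bar u}\big).$$
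Thus $\bar u$ is bounded by an absolute constant. For large $n$ this contradicts $\bar u\ge50\log n$, and Theorem 2.5 is proved.

## 7. Proof of the rigidity theorem

We first interpret $\tau(f)$ as the average rate at which $f$ moves points apart. Discreteness then bounds this rate from below. Let $a_R\in G$ be a translation of length $R$ along a fixed geodesic through $0$, and put
$$\delta_R(g)=d\big(f(g\cdot0),\,f(ga_R\cdot0)\big).$$
This is a function on $\Gamma\backslash G$.

**(7.1) Lemma.** *For $f$ as in (2.4) we have $\mathbb E\log\cosh\delta_R=\tau(f)\log\cosh R$. In particular $\mathbb E\,\delta_R\le\tau(f)R+\log2$.*

**Proof:** Consider the function
$$\Psi(z)=\mathbb E\log\cosh^2d\big(f(g\cdot0),f(gz)\big)=\mathbb E\big[-\log(1-|F(z)|^2)\big].$$
It is smooth and $U(n)$-invariant, and it vanishes at $0$. Moreover $\Delta\Psi(z)=\mathbb E\,u(gz)=\bar u$. So $\Psi+\tau(f)\log(1-r)$ is a radial solution of $\Delta w=0$ that vanishes at $0$. By the maximum principle it is zero. The second assertion follows from $t-\log2\le\log\cosh t\le t$.

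**(7.2) Lemma.** *If $f$ is holomorphic and equivariant for a discrete and faithful representation $\rho$, then $\tau(f)\ge n/m$.*

(7.3) **Proof:** Write $\tau=\tau(f)$ and fix $0<\varepsilon<1$. In this proof, implied constants may depend on everything except $R$. By Lemma 7.1 and Markov's inequality, for large $R$ the set where $\delta_R\le(\tau+\varepsilon)R$ has measure at least $\varepsilon/3$.

Choose a compact set $K\subset G$ whose image in $\Gamma\backslash G$ has measure greater than $1-\varepsilon/12$. Since $\mu$ is invariant under $a_R$, the set
$$E_R=\{g\in K:\ ga_R\in\Gamma K,\ \ \delta_R(g)\le(\tau+\varepsilon)R\}$$
has Haar measure at least $\varepsilon/6$.

For a single $\gamma\in\Gamma$, the set of $g\in K$ with $ga_R\in\gamma K$ has measure $O(e^{-2nR})$, uniformly in $\gamma$. To see this, fix $g\cdot0$. Then $ga_R\cdot0$ is uniformly distributed on a sphere of radius $R$, and it is required to lie in a set of bounded diameter. The outward radial segments of length one from that part of the sphere fill a region of bounded volume. The whole shell has volume comparable to $e^{2nR}$, which gives the estimate.

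So the number of $\gamma$ that arise from points of $E_R$ is at least a positive constant times $e^{2nR}$. Each of them satisfies
$$d\big(f(0),\rho(\gamma)f(0)\big)\le(\tau+\varepsilon)R+O(1).$$
Since $\rho$ is discrete and faithful, comparison of volumes in $\mathbb CH^m$ shows that only $O(e^{2m(\tau+\varepsilon)R})$ elements of $\Gamma$ satisfy this inequality. Letting $R\to\infty$ and then $\varepsilon\to0$ gives $n\le m\tau$.

(7.4) We use the following known theorem. It is due to Corlette [6], Siu [18] and Carlson–Toledo [5] for uniform lattices, and to Koziarz and Maubon (Theorem B and §2 of [14]) in general.

*Let $\Gamma\subset PU(n,1)$, $n\ge2$, be a torsion-free lattice, and let $\rho:\Gamma\to PU(m,1)$ have no fixed point on the boundary of $\mathbb CH^m$. Then there is a $\rho$-equivariant harmonic map $\mathbb CH^n\to\mathbb CH^m$ of finite energy. It is holomorphic or antiholomorphic if its real rank is at least three at some point.*

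**Proof of Theorem 2.2**

(7.5) Enlarge $n_0$ so that $50c\log n_0\ge1$, and suppose first that $\Gamma$ is torsion-free. A discrete group fixing a boundary point is virtually nilpotent, and $\Gamma$ is not. So (7.4) provides an equivariant harmonic map $f$.

We check that $f$ has rank at least three somewhere. If $\Gamma$ is uniform, let $\Gamma_0=\Gamma$. Otherwise let $\Gamma_0$ be the group of unipotent elements of a cusp stabilizer, which is a lattice in the Heisenberg group. Then $H^k(\Gamma_0,\mathbb R)\ne0$, with $k=2n$ or $2n-1$ respectively. Since $\rho$ is discrete and faithful, $f$ induces a homotopy equivalence
$$\Gamma_0\backslash\mathbb CH^n\longrightarrow\rho(\Gamma_0)\backslash\mathbb CH^m.$$
So some $k$-form has non-zero pullback, and the rank of $f$ is at least $k\ge3$ at some point.

After complex conjugation of the target if necessary, $f$ is therefore holomorphic. By Lemma 7.2,
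$$\tau(f)\ge\frac nm\ge\frac{50\log n}n.$$
Since $m\le cn^2$, Theorem 2.5 shows that $f$ is a totally geodesic isometric embedding.

(7.6) If $\Gamma$ has torsion, apply (7.5) to a torsion-free normal subgroup $\Gamma'$ of finite index. The image of $f$ is the convex hull of the limit set of $\rho(\Gamma')$, so it is preserved by $\rho(\Gamma)$. For $\gamma\in\Gamma$, the isometries $f^{-1}\rho(\gamma)f$ and $\gamma$ induce the same automorphism of $\Gamma'$. A lattice has trivial centralizer, so they are equal. Thus $f$ is equivariant for all of $\Gamma$, and the theorem is proved.

**Proof of Corollary 2.7**

(7.7) If $\rho(\Gamma)$ fixed a boundary point, a Busemann function at that point would give an invariant primitive of $\omega$, and $\operatorname{vol}(\rho)$ would vanish. So (7.4) applies. Since $\operatorname{vol}(\rho)\ne0$, the harmonic map $f$ has rank $2n$ somewhere, and we may take it to be holomorphic. By Lemma 3.7,
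$$|\operatorname{vol}(\rho)|=\mathbb E\det(f^*\omega)\le\tau(f)^n.$$
Hence $\tau(f)\ge50\,n^{-1}\log n$, and $\rho$ is standard by Theorem 2.5.

## 8. Notation

| | |
|---|---|
| $a,\ x,\ y$ | squared norms of $F_1$, $F_2$, $F_3$; (3.4) |
| $B_{k,l}$, $[p]$ | mean inner products of harmonic Taylor terms; (5.1), (5.4) |
| $D$, $r$ | Euclidean Laplacian and squared radius; (3.1) |
| $\Delta$, $\Lambda$ | invariant Laplacian and its negative; (3.3), §5 |
| $\mathbb E$, $\mu$ | mean and probability measure on $\Gamma\backslash G$; (3.3) |
| $F$, $F_k$ | the map $f$ normalized at a point, and its homogeneous parts; (3.4) |
| $P^\circ$, $\preceq$ | harmonic part and order on polynomials; (3.1), (3.2) |
| $\phi_{k,l}$, $\phi_k$ | Taylor terms of a potential; (3.3) |
| $\psi$ | potential of $f^*\omega$; (3.4) |
| $s$ | $\min(\bar u,n-\bar u)$; before (3.8) |
| $S_k$, $T_k$ | quantities bounding the means of Taylor terms; (5.5) |
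| $\tau(f)$ | normalized Toledo invariant; (2.4) |
| $u$, $\bar u$, $u^*$ | trace of $f^*\omega$, its mean, and its spherical mean; (2.4), (3.4) |

Standard facts about the ball, its automorphisms and its invariant Laplacian can be found in [17].
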